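\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\VV{{\mathbb V}}
\def\B{{\cal B}}
\def\E{{\cal E}}
\def\F{{\cal F}}
\def\Hg{{\cal H}}
\def\Lb{{\cal L}}
\def\V{{\cal V}}
\def\Mg{{\cal M}_g}
\def\Z{{\cal Z}}
\def\Op{{\rm Op}}
\def\tr{{\rm tr}\,}
\def\gr{{\rm gr}\,}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\stat#1{\medskip\noindent{\bf #1.}}
\def\pf{\smallskip\noindent{\it Proof}. }

\title{Irreducible representations of the moduli algebra\\ at roots of 1 and geometric quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The moduli algebra (the Kauffman bracket skein algebra) of a closed surface of genus $g\geq 3$ is considered at the root of 1 of $SU(2)$ Chern--Simons theory of level $k$. Its representations are constructed from differential operators which map half-forms on the moduli space of bundles to sections of the $k$-th power of the theta bundle. One fixes the values of the quantum Hitchin Hamiltonians, that is, a complex projective structure on the surface. The resulting representation is proved to be irreducible, of dimension $2^g(k+2)^{3g-3}$, and its central character is proved to be the holonomy of the projective structure. All irreducible representations with non-elementary central character are obtained in this way. This gives a precise form to a suggestion of Frolov that a point of the spectrum of the centre is a choice of polarization.
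\end{abstract}

\section{Introduction}

The moduli space of flat $SL(2)$ connections on a closed oriented surface $\Sigma$ of genus $g$ can be quantized in two ways. Combinatorial quantization \cite{FR,AGS,BR} deforms the algebra of functions and needs no complex structure. Geometric quantization \cite{ADW,Hi} starts from a complex structure on $\Sigma$, which gives a polarization, and produces holomorphic sections of a line bundle. We first recall the objects on both sides. Throughout the paper $g\geq 3$, the level $k$ is a positive integer, and
\[
p=k+2,\qquad A=-\exp(\pi i/2p),\qquad q=A^2=\exp(\pi i/p).
\]
We take the moduli algebra in its Wilson loop form (see \cite{BFK,GJS} for the relation to graph algebras).

\stat{Definition 1} The moduli algebra $\Mg$ is the complex span of the isotopy classes of framed links in $\Sigma\times{\mathbb R}$ modulo the Kauffman relations: a crossing equals $A$ times one of its smoothings plus $A^{-1}$ times the other, and a trivial circle equals $\delta=-A^2-A^{-2}$. The product is given by stacking.

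\medskip
Let ${\cal X}$ be the quotient of the $SL_2(\C)$ character variety of $\Sigma$ by $H^1(\Sigma,\pm1)$, and let $T_n$ be the polynomial with $T_n(t+t^{-1})=t^n+t^{-n}$. The following facts are due to Bonahon and Wong \cite{BW1} and to Frohman, Kania-Bartoszynska and L\^e \cite{FKL1,FKL2}.
\begin{itemize}
\item[Z1)] The algebra $\Mg$ is a finite module over its centre, and $\Z(\Mg)=\C[{\cal X}]$. For a simple closed curve $\g$ the element $T_p(\g)^2$ is central and corresponds to the function $(\tr\rho(\g))^2$.
\item[Z2)] A smooth point of ${\cal X}$ is the central character of exactly one irreducible representation. Its dimension is $2^gp^{3g-3}$.
\end{itemize}

That the spectrum of the centre at a root of 1 consists of flat connections was observed by Frolov \cite{Fr}, for roots of odd order and for his version of the moduli algebra. He asked how this picture is related to geometric quantization, and suggested that a point of the spectrum should correspond to a polarization. The usual space of theta functions cannot answer the question. It is the Witten--Reshetikhin--Turaev space \cite{AU} for every polarization, so it accounts for a single point of the spectrum. We shall replace theta functions by differential operators.

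Let $X$ be the surface $\Sigma$ with a complex structure, $K$ its canonical bundle, and $M$ the moduli space of stable rank two bundles on $X$ with trivial determinant. Let $\Lb$ be the theta bundle on $M$. The bundle of half-forms is $\Lb^{-2}$. Let $\Op$ be the affine space of projective structures on $X$. A point $\chi\in\Op$ is written in a local coordinate as an equation $y''=u(z)y$, and its holonomy is a point $\rho_\chi\in{\cal X}$. By a theorem of Beilinson and Drinfeld \cite{BD}, the algebra of global differential operators on $\Lb^{-2}$ is $\C[\Op]$. It is generated by the quantum Hitchin Hamiltonians $S(z)$, and the value of $S(z)$ at $\chi$ is $u(z)$.

\stat{Definition 2} Let $\D$ be the space of algebraic differential operators on $M$ from $\Lb^{-2}$ to $\Lb^k$. It is a right $\C[\Op]$-module. The quantization associated with a projective structure $(X,\chi)$ is
\[
V(X,\chi)=\D\big/\D\,{\mathfrak m}_\chi ,
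\]
where ${\mathfrak m}_\chi\subset\C[\Op]$ is the maximal ideal of $\chi$.

\medskip
One can think of $V(X,\chi)$ as the space of theta functions with coefficients in the Hecke eigensheaf of $\chi$. The result of the paper is the following.

\stat{Theorem} {\it 1) The module $\D$ is free of rank $2^gp^{3g-3}$. The algebra $\Mg$ acts in a natural way by holomorphic endomorphisms of the corresponding vector bundle on $\Op$.

2) For every projective structure $(X,\chi)$ the representation $V(X,\chi)$ is irreducible, and its central character is the holonomy $\rho_\chi$.

3) Every irreducible representation of $\Mg$ with non-elementary central character is isomorphic to some $V(X,\chi)$. Two of these representations are isomorphic if and only if the two projective structures have the same holonomy.}

\medskip
A character is non-elementary if its image is not conjugate into $PSU(2)$ and preserves no point or pair of points of ${\mathbb P}^1$. Such characters form an open dense set. The holonomy map from the space of all projective structures on $\Sigma$ to ${\cal X}$ is a local isomorphism \cite{He}. So on this set a point of $Spec(\Z(\Mg))$ is locally the same thing as a polarization together with values of the Hitchin Hamiltonians. Different polarizations with the same holonomy give isomorphic quantizations.

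Let us mention the closest earlier work. Representations with nontrivial central character have been constructed, at roots of 1 with $A^2$ of odd order, from triangulations \cite{BW3}, pants decompositions \cite{DS}, handlebodies \cite{FKL2} and, for abelian characters, non-semisimple field theories \cite{KK}. None of these constructions involves a complex structure. The operators by which $\Mg$ acts below are the loop operators of Verlinde \cite{Ve}, and their construction follows the analysis of the Knizhnik--Zamolodchikov equation in \cite{TK}. Such operators and their relation to the Hitchin system are discussed for Liouville theory in \cite{Te}. Brane quantization predicts that Hitchin fibres give representations at roots of 1 (see \cite{GK} for the punctured torus). Our theorem also agrees in spirit with the quantum Betti Langlands conjecture \cite{BN}, for which a functor is constructed in \cite{Bo}. We use nothing from these last four papers.

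The paper is arranged as follows. In the second section we prove that $\D$ is free and recall the Knizhnik--Zamolodchikov--Bernard (KZB) connection. In the third section we construct the action of $\Mg$. In the fourth section we show that the equation $y''=uy$ appears in the KZB connection when $p$ marked points are fused. In the fifth section we deduce the value of the central character and finish the proof. Open questions are listed in the Conclusion, and one computation with currents is given in the Appendix.

\section{Differential operators on the moduli space}

Let $\B$ be the stack of rank two bundles on $X$ with trivial determinant, $\B^s$ its stable part and $\E$ the universal bundle. The cotangent stack $\Hg$ consists of pairs $(E,\Phi)$ with $\Phi\in H^0({\rm ad}E\otimes K)$. We denote its semistable part by $\Hg^{ss}$ and use the following facts about the Hitchin map $\det:\Hg\to H^0(K^2)$.
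\begin{itemize}
\item[a)] The stack $\Hg$ is a local complete intersection and the Hitchin map is flat. The sheaf ${\cal D}$ of differential operators on $\Lb^{-2}$ is defined on all of $\B$, the sheaf $\gr{\cal D}$ is the direct image of ${\cal O}_{\Hg}$, and $\gr\C[\Op]=\C[H^0(K^2)]$ \cite{BD}.
\item[b)] The stack $\Hg^{ss}$ has a good moduli space which is proper over $H^0(K^2)$ \cite{Ni}. The general fibre is a Prym variety of dimension $3g-3$, on which $\Lb$ is a polarization with $h^0=2^g$ \cite{BNR}. Among stable pairs, those with $E$ not stable have codimension at least two \cite{Fa}.
\item[c)] $H^i(\Hg^{ss},\Lb^m)=0$ for $i>0$ and $m>0$ \cite{HL}.
\item[d)] A general bundle $E$ has no nonzero nilpotent $\Phi$ \cite{La}. Hence the map $\det:H^0({\rm ad}E\otimes K)\to H^0(K^2)$ is finite and surjective.
\end{itemize}

Let $T$ be a smooth connected variety with maps $x_1,\dots,x_n$ to $X$, and let $W$ be a tensor product of symmetric powers $S^{j_i}\E_{x_i}$. The sheaf
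\[
\V=\Lb^p\otimes W\otimes{\cal D}
\]
on $\B\times T$ is the sheaf of differential operators along $\B$ from $\Lb^{-2}$ to $\Lb^k\otimes W$. Its sections over $\B^s$ form a quasi-coherent sheaf $\F(W)$ on $\Op\times T$.

\stat{Proposition 1} 1) The sheaf $\F(W)$ is coherent and torsion free.

2) Let $T$ be affine and let $z=0$ be a smooth divisor in $T$. A section of $\V/z\V$ over $\B^s\times T$ which lifts to $\V/z^m\V$ for every $m$ lifts to $\V$.

3) The $\C[\Op]$-module $\D$ is free of rank $2^gp^{3g-3}$.

\pf We may assume that $T$ is affine. Choose an open substack $\B'\subset\B$ of finite type whose cotangent stack $\Hg'$ contains $\Hg^{ss}$. If a pair is not stable, then $\Phi$ preserves a line subbundle and $-\det\Phi$ is the square of a 1-form. Such squares have codimension $2g-3\geq3$. By a) and b), the complement of $\Hg^{ss}$ in $\Hg'$ has codimension at least three, and the complement of $T^*\B^s$ has codimension at least two.

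The stack $\Hg'$ is Cohen--Macaulay, so the local cohomology of $\gr\V$ along the complement of $\B^s$ vanishes in degrees 0 and 1. Therefore sections of $\V$ and of $\V/z^m\V$ extend uniquely from $\B^s\times T$ to $\B'\times T$. For the same reason
\be
H^i(\B'\times T,\gr\V)=H^i(\Hg^{ss}\times T,\Lb^p\otimes W),\qquad i=0,1.
\label{gr}
\ee
By b) these modules are finitely generated over $\C[H^0(K^2)\times T]$. The module $H^i(\B'\times T,\V)$ has an exhaustive filtration, bounded below, whose graded module is a subquotient of (\ref{gr}). So it is finitely generated over $\C[\Op\times T]$ for $i=0,1$. There is no torsion in $\F(W)$ because symbols multiply and $T^*\B^s\times T$ is integral. This proves 1).

Let $v_m$ be a lift of $v$ to $\V/z^m\V$, and let $c_m\in H^1(\B'\times T,\V)$ be the obstruction to lifting $v_m$ to $\V$. Then $z^mc_m=0$ and $c_1=z^{m-1}c_m$. In a finitely generated module all the $z$-power torsion is killed by one fixed power of $z$. Hence $c_1=0$, which proves 2).

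If there are no marked points, then by c) and (\ref{gr}) we have $\gr\D=H^0(\Hg^{ss},\Lb^p)$. The Hitchin map is flat and there is no higher cohomology, so this graded module is projective and therefore free. Its rank is the dimension of $H^0(\Lb^p)$ on a general fibre, which is $2^gp^{3g-3}$. A homogeneous basis lifts to a basis of $\D$. This proves 3).

\stat{Remark 1} Statements 1) and 2) also hold for $\V=\Lb^k\otimes W$, with $\Op$ replaced by a point. One takes for $\B'$ the stack of semistable bundles, which has a projective good moduli space and in which the complement of $\B^s$ has codimension $g-1$.

\medskip
We now recall the KZB connection \cite{TUY,FB,BF}. We need it as a differential operator on local sections. Let $\widehat\B$ be the space of bundles trivialized on the formal neighbourhood of the points $x_1,\dots,x_n$, which need not be distinct. An element $a\in sl_2$ and a function $\varphi$ on the punctured neighbourhood define a first order operator $a[\varphi]$ on sections of $\Lb^m$ over $\widehat\B$. These operators obey the Leibniz rule for products of sections, and
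\[
\big[a[\varphi],b[\psi]\big]=[a,b][\varphi\psi]+m\,\tr(ab)\,{\rm Res}\,\psi\,d\varphi .
\]
A section of $\Lb^m\otimes W$ on $\B$ is a section of $\Lb^m$ on $\widehat\B$ with values in $\bigotimes S^{j_i}\C^2$ which is killed by $a[\psi]+\sum_i\psi(x_i)a^{(i)}$ for all regular $\psi$.

Let $t$ be a coordinate near $x_i$ and $z_i=t(x_i)$. Let $\varphi_i$ be a function with a single pole, at $x_i$, where $\varphi_i=(t-z_i)^{-1}+O(t-z_i)$. Let $J^a$ be a basis of $sl_2$ which is orthonormal for the trace form. For $m\neq-2$ the connection is
\be
\nabla_i=\partial_{z_i}+\frac1{m+2}\sum_aJ^{a(i)}\Big(J^a[\varphi_i]+\sum_{l\neq i}\varphi_i(x_l)J^{a(l)}\Big).
\label{kzb}
\ee
These operators act on local sections of $\Lb^m\otimes W$, do not depend on the choice of $\varphi_i$, and commute with each other. Under a change of coordinate the flat sections transform as differentials of weight $j_i(j_i+2)/4(m+2)$. For points in one chart one can take $\varphi_i=(t-z_i)^{-1}$. So the only singular terms of $\nabla_i$ are
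\be
-\frac1{m+2}\,\frac{\Omega_{il}}{z_i-z_l},\qquad \Omega=\sum_aJ^a\otimes J^a .
\label{pole}
\ee
Formula (\ref{kzb}) also shows the following {\it fusion property}. The sum of the $\nabla_i$ over a group of points is regular when these points collide. On the diagonal this sum and the remaining $\nabla_l$ become the operators (\ref{kzb}) in which the group is replaced by one point carrying the tensor product of the representations.

We shall use one more description. Let $x$ be a point with coordinate $z$, distinct from the points which enter $W$. Let $e,h,f$ be the standard basis of $sl_2$, and put $a_n=a[(t-z)^n]$, the function being zero near the other points. Taking the highest component identifies sections of $\Lb^m\otimes S^j\E_x\otimes W$ with {\it singular vectors} of weight $j$:
\[
e_0v=f_1v=0,\qquad h_0v=jv .
\]
In these terms $\nabla=\partial_z-L_{-1}$, where $L_{-1}$ is the Sugawara operator, and $\nabla$ commutes with all $a_n$. The Hitchin Hamiltonian is $S(z)=\frac12\sum_aJ^a_{-1}J^a_{-1}$.

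Since $[f_1,e_{-1}]=m-h_0$, we have a first order operator
\be
e_{-1}:\ \Lb^m\otimes S^m\E_x\otimes W\longrightarrow\Lb^m\otimes S^{m+2}\E_x\otimes W .
\label{null}
\ee
It commutes with $\nabla$. Its symbol is multiplication by $\Phi(x)\in S^2E_x$.

Composition on the left with the operators (\ref{kzb}) for $m=k$ gives a flat connection on $\F(W)$ along the space of distinct points. This connection commutes with $\C[\Op]$.

\section{The action of the moduli algebra}

Let $\F_n$ be the analytic sheaf $\F(\E_{x_1}\otimes\dots\otimes\E_{x_n})$ on $\Op\times X^n$. A permutation of the points will act on it by the permutation of the factors {\it multiplied by its sign}.

Let $C_n$ be the space of unordered $n$-tuples of distinct points of $X$, each with a nonzero tangent vector $\xi_i$. Put $\nu=3/4p$. Flat sections of $\F_n$ multiplied by $\prod\xi_i^{\nu}$ do not depend on the coordinates. By \cite[I.2.23]{De} they form a local system $\VV_n$ on $C_n$ whose fibres are coherent analytic sheaves on $\Op$. The sheaf $\VV_0$ is the vector bundle associated with $\D$.

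Consider a point of $X^n$ at which $x_1=x_2$ and no other $x_i$ equals $x_1$. Put
\[
z=z_1-z_2,\qquad N=\frac z2(\nabla_1-\nabla_2).
\]
By (\ref{pole}) the operator $N$ is regular, $Nz=z(N+1)$, and $N=-\Omega/p$ modulo $z$. We have $\E_x\otimes\E_x={\cal O}\epsilon\oplus S^2\E_x$, where $\epsilon$ is the volume element. On these summands $-\Omega/p$ has the eigenvalues $3/2p$ and $-1/2p$.

\stat{Proposition 2} Let $v$ be a section of $\F(\E_x\otimes\E_x\otimes\E_{x_3}\otimes\cdots)$ on the diagonal which belongs to one of the two summands, and let $a$ be the corresponding eigenvalue. Then locally $v$ has a unique extension $\widetilde v\in\F_n$ with $N\widetilde v=a\widetilde v$. The flat sections of $\F_n$ near the diagonal are exactly the sums
\be
z^{-3/2p}\,\widetilde{\epsilon\otimes v}+z^{1/2p}\,\widetilde w ,
\label{ope}
\ee
where $v$ is a flat section of $\F_{n-2}$ and $w$ is a flat section of $\F(S^2\E_x\otimes\E_{x_3}\otimes\cdots)$.

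\pf The two eigenvalues differ by $2/p$, which is not an integer. So $N-a$ is invertible on $z^j\V/z^{j+1}\V$ for all $j\geq1$. Locally on $\B^s$ an algebraic section $v$ therefore has a unique lift to an eigenvector in $\V/z^m\V$, and by uniqueness these lifts glue. By Proposition 1, $v$ extends to $\F_n$. Thus $\F_n/z\F_n$ is the sheaf named in the statement.

Choose local generators of $\F_n$ which are eigenvectors modulo $z$. On them $N$ is given by a matrix $\Theta_0+z\Theta_1$, with $\Theta_0$ constant and diagonal and $\Theta_1$ holomorphic. The equation $N\widetilde v=a\widetilde v$ then follows from a non-resonant Fuchsian system with parameters, which has a convergent solution with the required initial value. An eigenvector divisible by $z$ is divisible by all powers of $z$, so it is zero. Hence $\widetilde v$ is unique.

The map $v\mapsto\widetilde v$ induces a map to $\F_n$ from the pull-back of $\F_n/z\F_n$ under the projection to the diagonal. It is an isomorphism modulo $z$ and $\F_n$ has no torsion, so it is an isomorphism. The operators $\nabla_1+\nabla_2,\nabla_3,\dots,\nabla_n$ commute with $N$ and hence with this map. The fusion property now gives (\ref{ope}), since a point with the trivial representation drops out of (\ref{kzb}). The proposition is proved.

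\medskip
Put $\eta=-\xi_1\xi_2/z^2$. Up to a factor $1+O(z^2)$ this quantity does not depend on the coordinate, and it is symmetric in the two points. The condition $\eta>0$ describes the framings of the two branches of a framed arc near a maximum or a minimum. For a close pair with $\eta>0$ we define
\[
\a:\VV_{n-2}\to\VV_n,\qquad \a v=\eta^{\nu}\,\widetilde{\epsilon\otimes v}.
\]
Let $\b:\VV_n\to\VV_{n-2}$ be the left inverse of $\a$ which kills the second term of (\ref{ope}). Because of the sign in the action of permutations, $\a$ and $\b$ do not depend on the order of the pair.

Let $\sigma$ be the counterclockwise exchange of the two points, with constant framings. By (\ref{ope}) it acts on the image of $\a$ by $e^{-3\pi i/2p}=-A^{-3}$, and on the kernel of $\b$ by $-e^{\pi i/2p}=A$. In other words
\be
\b\a=1,\qquad \sigma=A+A^{-1}\delta\,\a\b,\qquad A\sigma-A^{-1}\sigma^{-1}=A^2-A^{-2}.
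\label{kauf}
\ee
We orient $\Sigma\times{\mathbb R}$ so that $\sigma$ is the crossing whose vertical smoothing has coefficient $A$.

\stat{Proposition 3} Assign to a framed braid in $\Sigma\times{\mathbb R}$ the parallel transport in $\VV_n$, to a minimum the map $\a$, and to a maximum the map $\delta\b$. This defines a functor on framed tangles in $\Sigma\times{\mathbb R}$ which satisfies the Kauffman relations. In particular $\Mg$ acts on $\VV_0$.

\pf A tangle in general position is a composition of braids, minima and maxima. A generic isotopy consists of moves of three kinds, which we check in turn.

1) The critical points keep their order, while the braids and the positions of the extrema are deformed. By Proposition 2, $\a$ and $\b$ are maps of local systems on the whole space of configurations with a marked close pair and $\eta>0$, and $\VV_{n-2}$ does not depend on the position of the pair. So such a move changes nothing.

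2) Two distant critical points exchange their heights. Both $\a_{12}\a_{34}v$ and $\a_{34}\a_{12}v$ are equal to $\eta_{12}^\nu\eta_{34}^\nu$ times a holomorphic section which is an eigenvector of $N_{12}$ and $N_{34}$ and has the value $\epsilon\otimes\epsilon\otimes v$ on the intersection of the two diagonals. By Proposition 2, applied twice, such a section is unique. So the maps $\a$ commute. By (\ref{kauf}) the projector $\a_{12}\b_{12}$ is a polynomial in the exchange of the first two points. By 1) it commutes with $\a_{34}$ and $\b_{34}$. As the maps $\a$ are injective, it follows that $\b_{12}$ commutes with $\a_{34}$ and with $\b_{34}$.

3) A minimum and a maximum cancel. Put three points on a line, and let $\sigma_1,\sigma_2$ be the exchanges of neighbours. By 1) a strand can be moved past a newly created pair on either side, so
\[
\a_{12}=\sigma_2^{\pm1}\sigma_1^{\pm1}\a_{23}.
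\]
Put $Z=\b_{23}\a_{12}$. Since $\b_{23}\sigma_2=-A^{-3}\b_{23}$, we get $\b_{23}\sigma_1^{\pm1}\a_{23}=-A^{\pm3}Z$. The last relation in (\ref{kauf}) gives
\[
(A^{-4}-A^4)Z=A^2-A^{-2}.
\]
As $p\geq3$, we have $A^8\neq1$, and so $\delta Z=1$. The mirror image is treated in the same way.

Finally, the first two relations in (\ref{kauf}) are the Kauffman relations. This proves the proposition, and with it the first part of the Theorem.

\stat{Remark 2} By Remark 1, all of this section applies to sections of $\Lb^k\otimes W$ in place of differential operators. One then obtains the usual loop operators on the Verlinde space $H^0(M,\Lb^k)$. We shall use this for $k=1$.

\section{Fusion of $p$ points and the projective structure}

We write $\VV_n(\chi)$ for the fibre of $\VV_n$ at $\chi\in\Op$. It is a local system of finite-dimensional spaces, and $\VV_0(\chi)=V(X,\chi)$. For $\rho\in{\cal X}$ and a closed curve $\g$, let $\ell_\rho(\g)\geq0$ be the logarithm of the spectral radius of $\rho(\g)$. We abbreviate $\ell_{\rho_\chi}$ to $\ell_\chi$.

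Choose a nonzero holomorphic 1-form on $X$ and an open disc containing its zeros. Let $X^\circ$ be the complement of the disc. On $X^\circ$ we use the coordinates $z$ in which the form equals $dz$. Put $p$ distinct points $y_1,\dots,y_p$ in the disc. Put $p$ more points at $z+w_1,\dots,z+w_p$, where $w_1=0$ and the $w_i$ are small and distinct, and frame them by $\partial_z$. Moving $z$ with all $w_i$ and $y_i$ fixed gives a representation of $\pi_1(X^\circ)$ in $\VV_{2p}(\chi)$. We call it the {\it cluster representation}.

\stat{Proposition 4} For $(\chi,y_1,\dots,y_p)$ in a nonempty Zariski open set, the cluster representation has an irreducible subquotient in which every eigenvalue of every simple closed curve $\g$ has modulus $\exp(\pm\ell_\chi(\g))$.

\pf We begin with level one. It is well known that $\Lb^m\otimes S^j\E_x\otimes W$ has no global sections for $j>m$, if $W$ involves only points different from $x$. Indeed, on the stack of bundles with a line in $E_x$ the corresponding line bundle has degree $m-j$ on the Hecke curves, and $W$ is trivial on them. Let ${\cal U}_y$ be the bundle with fibre $H^0(\Lb\otimes\E_x\otimes\E_y)$ and with the connection (\ref{kzb}) in $x$.

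\stat{Lemma 1} The bundle ${\cal U}_y$ is nonzero, and the eigenvalues of its monodromy along a simple closed curve have modulus one. Every section $s$ of it, regarded as a singular vector, satisfies $e_{-1}s=0$. A flat section satisfies $\partial_zs=\frac12h_{-1}s$.

\smallskip
At level one the second term in (\ref{ope}) is absent. So the map $\a$ from $H^0(M,\Lb)\neq0$ is an isomorphism, and $\sigma$ is a scalar of modulus one. Bring $y$ close to $x$ without crossing the curve. Let $Y_1$ and $Y_2$ carry $x$ and $y$ around two parallel copies of the curve. The product $Y_1Y_2$ moves the pair as a whole, so it is a scalar of modulus one. On the other hand $Y_2=\sigma^{\pm1}Y_1\sigma^{\pm1}$. Hence $Y_1^2$ is a scalar of modulus one.

By (\ref{null}), $e_{-1}s$ is a global section of $\Lb\otimes S^3\E_x\otimes\E_y$, so it is zero. Then $e_{-1}f_0s=h_{-1}s$, and
\[
L_{-1}s=\tfrac13\big(e_{-1}f_0+\tfrac12h_{-1}h_0\big)s=\tfrac12h_{-1}s .
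\]
This proves the lemma.

\medskip
Now put $W=\E_{y_1}\otimes\dots\otimes\E_{y_p}$ and ${\cal U}={\cal U}_{y_1}\otimes\dots\otimes{\cal U}_{y_p}$. Given sections $s_i$ of ${\cal U}_{y_i}$, the product $s=s_1\cdots s_p$ is a section of $\Lb^p\otimes S^p\E_x\otimes W$. Since $p-2=k$, multiplication by $s$ is an operator of order zero in $\F(S^p\E_x\otimes W)$. Let $\bar s$ be its class in
\[
{\cal Q}=\F(S^p\E_x\otimes W)\big/\,e_{-1}\F(S^k\E_x\otimes W).
\]
This is a coherent sheaf with a connection $\nabla$ in $x$. If all $s_i$ are flat, then Lemma 1 and the Leibniz rule give
\be
e_{-1}s=0,\qquad \partial_zs=\tfrac12h_{-1}s .
\label{simple}
\ee
The next lemma is the main computation. It is deduced from (\ref{simple}) in the Appendix.

\stat{Lemma 2} If all $s_i$ are flat, then $\nabla^2\bar s=\bar s\cdot S(z)$ in ${\cal Q}$.

\medskip
Let us show that $\bar s$ is not a torsion section of ${\cal Q}$ when the $s_i$ are nonzero algebraic sections. Otherwise, for general $x$ and $y_i$, we would have $s\cdot H=e_{-1}P$ with $H\in\C[\Op]$ nonzero. We compare symbols. For a general bundle $E$ the binary form $s(E)\in S^pE_x\otimes W$ is nonzero, being a product of nonzero linear forms. It would be divisible by the quadratic form $\Phi(x)$ for all general $\Phi$.

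By d) there is a $\Phi$ with $\det\Phi(x)\neq0$. There is also a $\Phi$ for which $\det\Phi$ has a simple zero at $x$, and then $\Phi(x)$ is nilpotent and nonzero. So the forms $\Phi(x)$ fill a linear space of dimension at least two. But a nonzero binary form has only finitely many quadratic divisors up to scale. This is a contradiction.

Now fix general $\chi$ and $y_i$, and let $Q$ be the restriction of ${\cal Q}$ to $X^\circ$. It is a flat vector bundle, and by what has just been proved $\bar s\neq0$ in $Q$. We construct two flat subbundles of $Q$ which contain $\bar s$.

Let ${\cal J}$ be the bundle on $X^\circ$ with basis $\jmath_0,\jmath_1$ and connection $\nabla\jmath_0=\jmath_1$, $\nabla\jmath_1=u(z)\jmath_0$. Its monodromy is a lift of $\rho_\chi$ to $SL_2(\C)$. For flat $s$ put
\[
s\otimes\jmath_0\mapsto\bar s,\qquad s\otimes\jmath_1\mapsto\nabla\bar s .
\]
By Lemma 2 this is a flat map ${\cal U}\otimes{\cal J}\to Q$. Let $Q'$ be its image. By Lemma 1 the eigenvalues of a simple closed curve $\g$ in $Q'$ have modulus $\exp(\pm\ell_\chi(\g))$.

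Next restrict $\F_{2p}$ to the chosen values of $\chi$ and $y_i$. The result is still torsion free. Indeed, locally $\F_{2p}$ embeds algebraically in a free sheaf, and the cokernel is flat over a Zariski open set of values of $(\chi,y_i)$. By the fusion property, $\nabla_1+\dots+\nabla_p$ is a connection in $z$ which is regular for all small $w$. By \cite[I.2.23]{De} it defines a torsion free coherent sheaf $G$ on a ball in the $w$-space, with an action of $\pi_1(X^\circ)$.

When the $w_i$ are distinct, the fibre of $G$ is the cluster representation. An element of the group algebra which kills this representation kills $G$, because there is no torsion. So it kills the fibre $G_0$ at $w=0$. Thus $G_0$ is a module over the finite-dimensional algebra which acts faithfully in the cluster representation. Hence every composition factor of $G_0$ is a composition factor of that representation.

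Restriction to the diagonal followed by the projection $\E_x^{\otimes p}\to S^p\E_x$ gives a flat map from the bundle with monodromy $G_0$ to $Q$. Let $Q''$ be its image. It contains $\bar s$, which comes from the operator of multiplication by $s_1(x_1)\otimes\dots\otimes s_p(x_p)$. So $Q'\cap Q''\neq0$, and any irreducible flat subbundle of this intersection has the required properties. The proposition is proved.

\stat{Remark 3} The operator (\ref{null}) comes from the de Rham differential along the fibres of the Hecke correspondence. So Lemma 2 is a relative of the Hecke eigenproperty of \cite{BD} and of the differential equation for Hecke operators found in \cite{EFK}.

\section{The central character}

Let $\chi_0\in\Op$ be the projective structure given by the Fuchsian uniformization of $X$. We say that $\rho'\in{\cal X}$ {\it occurs} in $V(X,\chi)$ if the centre has a common eigenvector with character $\rho'$.

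\stat{Proposition 5} For all $\chi$ in a dense subset of a neighbourhood of $\chi_0$ there is a character $\rho'$ which occurs in $V(X,\chi)$ and satisfies
\be
\ell_\chi(\g)\in\Big\{0,\frac1p,\frac2p,\dots,1\Big\}\cdot\ell_{\rho'}(\g)
\label{len}
\ee
for every simple closed curve $\g$.

\pf Take $\chi$ and $y_i$ as in Proposition 4. Since $A^{4p}=1$, the skein $T_p(\g)^2=T_{2p}(\g)+2$ is transparent: it can be passed through any strand \cite{BW1,Le}. So these skeins act on every $\VV_n(\chi)$ and commute with all tangles and with each other. Let $\VV_n^\tau$ be their joint generalized eigenspaces. We write the eigenvalues as $\tau(\g)=(\lambda+\lambda^{-1})^2$ with $|\lambda|\geq1$, and put $\ell_\tau(\g)=\log|\lambda|$. The subquotient of Proposition 4 is irreducible, so it is a subquotient of one space $\VV_{2p}^\tau$. We fix this $\tau$.

Let $Y$ be the operator which carries one marked point around $\g$. Resolve the crossing of a loop parallel to $\g$ with the strand of this point. The Kauffman relation shows that the loop acts as $A^{\pm1}Y+A^{\mp1}Y^{-1}$. Hence every eigenvalue $y$ of $Y$ in $\VV_n^\tau$ satisfies
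\be
|y|=\exp\big(\pm\ell_\tau(\g)/p\big).
\label{one}
\ee

The motion of the cluster around $\g$ is $Y_1\cdots Y_p$, up to framings and a power of the full twist of the cluster. Here the $Y_i$ carry the points around disjoint parallel copies of $\g$, so they commute. The full twist commutes with their product. Its eigenvalues have modulus one, since it is central in the braid group and the eigenvalues of $\sigma$ have modulus one. Framings contribute scalars of modulus one. Comparing (\ref{one}) with Proposition 4, we obtain (\ref{len}) with $\ell_\tau$ in place of $\ell_{\rho'}$.

It remains to show that $\VV_0^\tau\neq0$. Let $n$ be the smallest even number with $\VV_n^\tau\neq0$, and suppose that $n\geq2$. Then all the maps $\b$ vanish on $\VV_n^\tau$, and by (\ref{kauf}) every exchange $\sigma$ acts on it as the scalar $A$.

Fix simple loops $a$ and $b$ which meet once. Carry the first point around $a$ and the second around $b$. In the braid group of the surface the commutator of these motions is a full twist of the two points. Also, the motions of the first and of the second point around $b$ differ only by exchanges. Hence the motion of the first point around the simple closed curve $c=aba^{-1}b^{-1}$ is a scalar of modulus one. By (\ref{one}) we get $\ell_\tau(c)=0$, and then $\ell_\chi(c)=0$. This is false for $\chi$ near $\chi_0$.

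So $n=0$. The whole centre preserves $\VV_0^\tau$ and has a common eigenvector in it. By Z1) its character $\rho'$ satisfies $\ell_{\rho'}=\ell_\tau$. The proposition is proved.

\medskip
The fraction in (\ref{len}) might depend on $\g$. The following rigidity statement shows that at the Fuchsian point it is always equal to 1.

\stat{Proposition 6} Let $\rho\in{\cal X}$ be Fuchsian and let $\rho'\in{\cal X}$. Suppose that the ratios $\ell_{\rho'}(\g)/\ell_\rho(\g)$, for essential simple closed curves $\g$, belong to a finite subset of $[1,\infty)$. Then $\rho'=\rho$.

\pf Lift $\rho$ and $\rho'$ to representations in $SL_2(\C)$. Let $a$ be a non-separating simple closed curve and let $b$ meet it once. All the curves $a^nb$ are simple. Let $\mu$, with $|\mu|>1$, be an eigenvalue of $\rho(a)$. Let $b_1,b_2$ be the diagonal entries of $\rho(b)$ in an eigenbasis of $\rho(a)$, so that $\tr\rho(a^nb)=b_1\mu^n+b_2\mu^{-n}$. These numbers are real. We have $b_1\neq0$ because the axes cross, and $b_1b_2\neq1$ because the two matrices have no common eigenvector. As $n\to\infty$,
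\[
\ell_\rho(a^nb)=n\log|\mu|+\log|b_1|+c\,\mu^{-2n}+O(\mu^{-4n}),\qquad c=\frac{b_1b_2-1}{b_1^2}\neq0 .
\]
For $\rho'$ we have $|\mu'|=|\mu|^r$ with $r\geq1$, and $b_1'\neq0$ because $\ell_{\rho'}(a^nb)\to\infty$. So
\[
\ell_{\rho'}(a^nb)=nr\log|\mu|+\log|b_1'|+{\rm Re}\big(c'\mu'^{\,-2n}\big)+O(\mu^{-4n}).
\]
The ratio of the two lengths tends to $r$ and takes finitely many values. So it equals $r$ for large $n$. The constant terms must then match, and the next terms give
\[
{\rm Re}\big(c'\omega^n\big)\longrightarrow rc\neq0,\qquad \omega=(\mu/\mu')^2,\quad|\omega|\leq1 .
\]
If $\omega\neq1$, the averages of the left side over $n$ tend to zero. Hence $\omega=1$. Thus $\tr\rho'(a)=\pm\tr\rho(a)$ for every non-separating simple closed curve $a$.

Represent $\Sigma$ as a regular $4g$-gon with opposite sides glued. The segments through the centre which join opposite sides give generators $\g_1,\dots,\g_{2g}$ of the fundamental group, any two of which cross once. The rotation by $\pi$ gives an automorphism $\iota$ which inverts all of them. After multiplying $\rho'$ by a sign character we may assume that $\tr\rho'(\g_i)=\tr\rho(\g_i)$. The curves $\g_i\g_j^{\pm1}$, $i\neq j$, are simple and non-separating. In the identity
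\[
\tr(\g_i\g_j)+\tr(\g_i\g_j^{-1})=\tr\g_i\ \tr\g_j
\]
all three terms are nonzero for $\rho$. So no sign can change, and $\tr\rho'(\g_i\g_j)=\tr\rho(\g_i\g_j)$.

The traceless parts of the $\rho(\g_i)$ and those of the $\rho'(\g_i)$ now have the same Gram matrix, of rank at least two. So they differ by an element of $O(3,\C)=\pm SO(3,\C)$, and $\rho'$ is conjugate to $\rho$ or to $\rho\circ\iota$. In both cases $\rho'$ is Fuchsian, and the non-separating simple geodesics have the same lengths as for $\rho$. These lengths determine the length of a separating simple geodesic, through their growth under the Dehn twist along it. The lengths of simple geodesics determine a hyperbolic structure, so $\rho'=\rho$. The proposition is proved.

\medskip\noindent{\it Proof of the Theorem}. The first part is contained in Propositions 1 and 3.

The holonomy of a projective structure is non-elementary and lifts to $SL_2(\C)$ \cite{GKM}. So it is irreducible and has trivial stabilizer in $H^1(\Sigma,\pm1)$, and $\rho_\chi$ is a smooth point of ${\cal X}$.

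Take a sequence $\chi_j\to\chi_0$ and characters $\rho_j'$ as in Proposition 5. The algebra acts by matrices which are continuous in $\chi$. Passing to a subsequence along which unit eigenvectors converge, we get a character $\rho'$ which occurs in $V(X,\chi_0)$ and still satisfies (\ref{len}). By Proposition 6, $\rho'=\rho_{\chi_0}$. By Z2), $V(X,\chi_0)$ then has an irreducible subrepresentation of dimension $2^gp^{3g-3}$. This is the dimension of the whole space, so $V(X,\chi_0)$ is irreducible.

Irreducibility is an open condition. So the centre acts by scalars for $\chi$ near $\chi_0$, and by analytic continuation for all $\chi$. We obtain a holomorphic map $\chi\mapsto\rho'_\chi$ from $\Op$ to ${\cal X}$.

Near $\chi_0$ lift $\rho_\chi$ and $\rho'_\chi$ to $SL_2(\C)$-characters which agree at $\chi_0$, and fix an essential simple closed curve $\g$. By (\ref{len}) and continuity, $\ell_{\rho'_\chi}(\g)=\ell_\chi(\g)$ near $\chi_0$. So the ratio of the larger eigenvalues of $\rho'_\chi(\g)$ and $\rho_\chi(\g)$ is a holomorphic function of modulus one, equal to 1 at $\chi_0$. It is therefore identically 1. Traces of simple closed curves generate the ring of functions on the character variety. Hence $\rho'_\chi=\rho_\chi$ near $\chi_0$, and so on all of $\Op$. By Z2) and the count of dimensions every $V(X,\chi)$ is irreducible. This proves the second part.

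By the theorem of Gallo, Kapovich and Marden \cite{GKM}, every non-elementary homomorphism $\pi_1(\Sigma)\to PSL_2(\C)$ which lifts to $SL_2(\C)$ is the holonomy of a projective structure on $\Sigma$. The third part now follows from the second and from the uniqueness in Z2). The Theorem is proved.

\stat{Remark 4} The Theorem implies that Wilson loops and Hitchin Hamiltonians form a complete set of observables. Let $F_1,\dots,F_r$ generate $\Mg$ as a module over its centre. By Burnside's theorem they span the endomorphisms of each $V(X,\chi)$. By Cartan's theorem B every holomorphic endomorphism of the bundle $\VV_0$ is then a sum $\sum f_iF_i$, where the $f_i$ are entire functions on $\Op$. The endomorphisms which commute with $\Mg$ are exactly the entire functions of the Hamiltonians.

\section{Conclusion}

We have obtained the irreducible representations of the moduli algebra with non-elementary central character by geometric quantization, and have identified the central character with the holonomy of a projective structure. Several questions remain open.

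Elementary characters, among them the unitary ones, are not holonomies of projective structures and are not covered by the Theorem. It is natural to try branched projective structures, with the half-forms twisted by the bundles $\E_x$ at the branch points. The case $g=2$ is excluded by the codimension estimates in the second section. We have also treated only the root of 1 which corresponds to an integer level. Other roots, including the roots of odd order considered in \cite{Fr}, should correspond to fractional levels.

For two projective structures with the same holonomy, the isomorphism between the two quantizations is unique up to a scalar. It plays the role of the parallel transport of \cite{ADW,Hi}, but we have no geometric formula for it. The first case to examine is that of two structures related by grafting.

Definition 2 makes sense for every simple group, with opers in place of projective structures. We expect the Theorem to extend to this case, the central character being a flat connection for the Langlands dual group.

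\section*{Appendix}

Here we prove Lemma 2. Let $N_p$ be the module over the affine algebra, of level $p$, generated by a singular vector $s$ of weight $p$ with the relation $e_{-1}s=0$. In this module
\[
e_{-1}f_0s=h_{-1}s,\qquad e_{-1}f_{-1}s=h_{-2}s,\qquad
L_{-1}s=\frac1{p+2}\Big(1+\frac p2\Big)h_{-1}s=\frac12h_{-1}s .
\]
Let $N_{-2}$ be the vacuum module of level $-2$, with vacuum vector 1 and translation operator $T$. The module $N_p\otimes N_{-2}$ has level $k$. We denote the currents acting on this tensor product by bold letters.

Let $\psi$ be a local section of $\Lb^{-2}$. By (\ref{simple}) and the Leibniz rule there is a map of modules from $N_p\otimes N_{-2}$ to the sections of $\Lb^k\otimes W$ on $\widehat\B$ which takes $s\otimes1$ to $s\psi$. We have $[\partial_z,a_{-n}]=na_{-n-1}$, $\partial_zs=L_{-1}s$ and $\partial_z\psi=0$. So under this map $\partial_z$ corresponds to $L_{-1}\otimes1+1\otimes T$.

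The mode $-1$ of the Sugawara field vanishes on $N_{-2}$, since it is central and kills the vacuum. Hence the Sugawara operator of the tensor product is
\[
{\bf L}_{-1}=\frac{p+2}p\,L_{-1}\otimes1+\frac1p\,C,\qquad
C=\sum_n\Big(e_n\otimes f_{-1-n}+f_n\otimes e_{-1-n}+\frac12h_n\otimes h_{-1-n}\Big).
\]
Thus the connection corresponds to the operator
\[
p\nabla=-2L_{-1}\otimes1+p\,1\otimes T-C ,
\]
which commutes with all the bold currents. Applying it to $s\otimes1$ gives
\begin{align*}
p\nabla(s\otimes1)&=-h_{-1}s\otimes1-f_0s\otimes e_{-1}1-\frac p2\,s\otimes h_{-1}1\\
&=-\frac p2\,s\otimes h_{-1}1-{\bf e}_{-1}(f_0s\otimes1).
\end{align*}
In $N_{-2}$ we have $e_0h_{-1}1=-2e_{-1}1$ and $h_1h_{-1}1=-4\cdot1$. So
\begin{align*}
p\nabla(s\otimes h_{-1}1)&=-h_{-1}s\otimes h_{-1}1+p\,s\otimes h_{-2}1-f_0s\otimes e_{-1}h_{-1}1-\frac p2\,s\otimes h_{-1}^21\\
&\qquad+2f_{-1}s\otimes e_{-1}1+2h_{-2}s\otimes1\\
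&=p\,s\otimes\Big(h_{-2}-\frac12h_{-1}^2\Big)1+{\bf e}_{-1}\big(2f_{-1}s\otimes1-f_0s\otimes h_{-1}1\big).
\end{align*}
Finally,
\[
S=e_{-1}f_{-1}-\frac12h_{-2}+\frac14h_{-1}^2,\qquad s\otimes e_{-1}f_{-1}1={\bf e}_{-1}(s\otimes f_{-1}1).
\]
These formulas together give
\be
\nabla^2(s\otimes1)-s\otimes S1={\bf e}_{-1}P
\label{ode}
\ee
for a vector $P$ of weight $p-2=k$.

The left side of (\ref{ode}) is a singular vector. Since ${\bf e}_0$ commutes with ${\bf e}_{-1}$ and $[{\bf f}_1,{\bf e}_{-1}]P=(k-{\bf h}_0)P=0$, the operator ${\bf e}_{-1}$ kills ${\bf e}_0P$ and ${\bf f}_1P$. But ${\bf e}_{-1}$ is injective on $N_p\otimes N_{-2}$, as one sees from the Poincar\'e--Birkhoff--Witt filtration of the second factor. So $P$ is singular.

The image of $P$ is therefore a section of $\Lb^k\otimes S^k\E_x\otimes W$, obtained from $\psi$ by a globally defined differential operator. In other words $P$ defines a section of $\F(S^k\E_x\otimes W)$, and (\ref{ode}) becomes $\nabla^2\bar s=\bar s\cdot S(z)$ in ${\cal Q}$.

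\end{document}
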